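# A Hopf argument for rare events: the Poisson law for hyperbolic measures without rates of mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold of any dimension. Let $\mu$ be an ergodic hyperbolic measure of positive entropy which is an SRB measure or an equilibrium state of a Hölder potential. We prove that visits to shrinking balls around $\mu$-almost every point converge to a Poisson process, along all radii. No rate of mixing, tower, or condition on annuli is assumed. The same conclusion holds for hard ball systems. For arbitrary targets with reasonable boundaries, every limit is compound Poisson, and we identify the defect in the relation between the extremal index and the mean cluster size. We also prove that every ergodic measure of positive entropy of a $C^{1+\alpha}$ diffeomorphism has the full thin annuli property.

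## 1. Introduction

Abadi, Freitas and Freitas [AFF] showed that rare events of a non-uniformly hyperbolic map can behave anomalously: mass escapes, and the extremal index is not the reciprocal of the mean limiting cluster size. Like most of the subject, their proof verifies mixing conditions from a rate of decay of correlations. For a general hyperbolic measure no such rate is available. This leaves two basic questions.

1. Are the limit laws of rare events always compound Poisson?
2. Are clustering and escape of mass always absent at typical points?

We answer both affirmatively for the natural measures of smooth ergodic theory.

### Setting

Let $M$ be a closed smooth Riemannian manifold, and let $B(x,r)$ denote a closed ball. Let $(\Omega,\mathbb P,T)$ be an invertible ergodic probability-preserving system. Let $X_0:\Omega\to M$ have law $\mu$, and put $X_j=X_0\circ T^j$. For an invertible map $f$ preserving $\mu$ we take $X_j=f^j$. For a non-invertible map we use the natural extension.

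Put $\psi_x(y)=\mu(B(x,d(x,y)))$. Call $x$ a **Poisson point** if
$$\mathcal N_n=\sum_{j\ge0}\delta_{(j/n,\;n\psi_x(X_j))}$$
converges in distribution to the Poisson process on $[0,\infty)^2$ with Lebesgue intensity. This is the two-dimensional process of [AFF, §4].

At a Poisson point, the number of visits to $B(x,r)$ up to time $t/\mu(B(x,r))$ converges to a Poisson variable of mean $t$ as $r\to0$. Hitting times are asymptotically exponential. Every strictly decreasing function of $d(x,\cdot)$ has extremal index $1$.

The following qualitative property replaces all mixing assumptions.

**Definition.** The process has a **Hopf product** if there exist a product probability space $(U\times S,\ m=m_U\otimes m_S)$, a measurable map $\Phi:U\times S\to\Omega$, measurable maps $Y_j:U\to M$ and $Y_{-j}:S\to M$ for $j\ge1$, and $\lambda>0$, such that:

- $Q:=\Phi_*m$ is absolutely continuous with respect to $\mathbb P$;
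- $m$-almost surely, $d(X_j\circ\Phi,Y_j)\le e^{-\lambda|j|}$ for all sufficiently large $|j|$.

One rectangle of stable and unstable manifolds on which $\mu$ is equivalent to a product measure suffices. The rectangle need not be Markov, and nothing is assumed about returns to it.

### Results

**Theorem A.** *Let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$. Let $\mu$ be an ergodic invariant probability with positive entropy and no zero Lyapunov exponent. Suppose that $\mu$ is an SRB measure, or an equilibrium state of a Hölder potential, or more generally has a Hopf product. Then $\mu$-almost every point is a Poisson point.*

On surfaces, positive entropy implies hyperbolicity. So Theorem A covers every ergodic measure of maximal entropy of every $C^{1+\alpha}$ surface diffeomorphism with positive topological entropy.

**Theorem B.** *Let a measurable map of $M$ preserve an ergodic absolutely continuous probability $\mu$ with a Hopf product. Then $\mu$-almost every point is a Poisson point. This applies to the collision map of any number $N\geq 2$ of hard balls on a torus of any dimension at least two.*

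The geometric input to Theorem A requires neither hyperbolicity nor product structure.

**Theorem C.** *Let $\mu$ be any ergodic probability of positive entropy for a $C^{1+\alpha}$ diffeomorphism of $M$. There is $A<\infty$ such that, for $\mu$-almost every $x$,*
$$\mu\{y:\ |d(x,y)-r|\le e^{-|\log r|^A}\}=o\big(\mu(B(x,r))\big)\qquad(r\to0).$$

For general targets, let $\partial_wE$ be the set of points within distance $w$ of both $E$ and $M\setminus E$. Call a sequence of Borel sets $(A_n)$ **regular** if
$$\sup_n n\mu(A_n)<\infty,\qquad n\mu(\partial_{e^{-\varepsilon n}}A_n)\to0\quad\text{for every }\varepsilon>0.$$
The second condition is very weak. It holds for the exceedance sets of any Hölder observable with a Hölder distribution function. If $\mu$ has bounded density, it holds for unions of boundedly many small balls with arbitrary centres.

**Theorem D.** *Suppose the process has a Hopf product, $(A_n)$ is regular, and $n\mu(A_n)\to\tau>0$. Put $N_n=\sum_{j\in\mathbb Z}1_{A_n}(X_j)\delta_{j/n}$. Every subsequence has a further subsequence along which $N_n$ converges to a compound Poisson process. Write $\theta\tau$ for its rate of clusters and $D$ for its cluster size. Along this subsequence, $\mathbb P(N_n(0,t]=0)\to e^{-\theta\tau t}$ and*
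$$\theta\,\mathbb ED=1-\kappa,\qquad \kappa=\lim_{K\to\infty}\limsup_n\ \mathbb P\big(N_n[-1,1]>K\mid X_0\in A_n\big).$$
*If $\theta=0$, the limit is the zero process and $\theta\,\mathbb ED$ means $0$.*

Thus the extremal index $\theta$ equals $1/\mathbb ED$ exactly when the cluster seen from a typical exceedance has tight size. Both examples of [AFF] have $\kappa=1/2$.

### Previous results

For interval maps, inducing removes the need for rates [BSTV, BT, FFT]. In higher dimension, the strongest results I know are the following.

- Chazottes and Collet [CC] treat Young towers with exponential tails and one-dimensional unstable manifolds.
- Pène and Saussol [PS] and Haydn and Wasilewska [HW] allow polynomial tails, but assume an estimate on annuli. In [PS], its validity in higher dimension is stated to be open.
- Bunimovich and Su [BS1] treat towers with polynomial tails in any dimension, with error terms. They need either a first-return tower whose base has null boundary, or a suitable exponentially mixing first-return map. This covers SRB measures of Axiom A and Hénon attractors.
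- In [BS2] they allow arbitrarily slow mixing for planar billiards whose first-return map is uniformly hyperbolic and satisfies growth lemmas.
- Dolgopyat, Fayad and Liu [DFL] assume multiple exponential mixing.
- Pawelec, Urbański and Zdunik [PUZ] prove thin annuli estimates for all radii for conformal systems, and otherwise only for most radii. Buczolich and Seuret [BuSe] obtain all radii for measures on $\mathbb R^d$ of lower dimension above $d-1$, and for planar measures of lower dimension at least $0.89$.

Theorem A removes the quantitative hypotheses, though it gives no error term. To my knowledge it is new even for general Hölder equilibrium states of Anosov diffeomorphisms in dimension at least three. Theorem B covers gases for which I know of no proved rate of mixing. Theorem C gives the Full Thin Annuli Property of [PUZ] without conformality or a Gibbs property. Theorem D gives the compound Poisson conclusion of Hsing, Hüsler and Leadbetter [HHL] without assuming their mixing condition.

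### Method

By Eagleson's principle [E], used for hitting times by Zweimüller [Z], limit laws do not change when $\mathbb P$ is replaced by $Q\ll\mathbb P$. As in Hopf's proof of ergodicity, under $Q$ the future visits depend essentially on $u$ alone and the past visits on $s$ alone. They are therefore independent (§3).

The same product structure excludes clusters (§4). There we follow [PS] in treating short returns by recurrence estimates and density points. For Theorem C we construct a measurable field of directions in which $\mu$ is spread out, and show that most spheres cross this field transversally (§5).

We use two standard facts about $M$. The differentiation theorem holds for every finite Borel measure [F, §§2.8–2.9]. For fixed $C$, balls of radius $C\rho$ centred at a $\rho$-separated set have bounded overlap.

## 2. Systems with a Hopf product

### SRB measures

For an ergodic hyperbolic SRB measure, Pesin theory provides a compact set $\Lambda$ of positive measure, a small piece of a Pesin block. It carries continuous families of discs $W^s(x),W^u(x)$ through the points $x\in\Lambda$, with these properties [BP; LY, Cor. 6.1.4].

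**(P1)** Forward iterates of $W^s(x)$ and backward iterates of $W^u(x)$ contract at a uniform exponential rate. For $x,y\in\Lambda$, the set $W^s(x)\cap W^u(y)$ is a single point $[x,y]$.

**(P2)** For $y,y'\in\Lambda$, the holonomy $[x,y]\mapsto[x,y']$ preserves sets of zero leaf volume.

**(P3)** The conditional measures of $\mu$ on unstable manifolds are equivalent to leaf volume.

These properties give a Hopf product. Take $U=S=\Lambda$ with the normalized restriction of $\mu$. Put $\Phi(x,y)=[x,y]$, $Y_j=f^jx$ and $Y_{-j}=f^{-j}y$. The approximation property follows from (P1).

For absolute continuity, let $\mu(E)=0$. By (P3), $E\cap W^u(y)$ has zero leaf volume for almost every $y$. Fix such a $y$. By (P2), the set $\{x\in\Lambda:[x,y]\in E\}$ has zero leaf volume in every $W^u(y')$. It is $\mu$-null by (P3). Fubini's theorem gives $Q(E)=0$.

### Billiards

Katok and Strelcyn [KS] establish (P1)–(P3) for the ergodic components of a smooth invariant measure with non-zero exponents of a map with singularities. This theory applies to semi-dispersing billiards; see [KSS].

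For hard balls we make the usual reduction by energy, momentum and translations, and take the radius small enough for the configuration space to have connected interior. The collision map then has non-zero exponents [Si1] and is ergodic [Si2]. So it has a Hopf product. Its phase space is a subset of a closed, possibly disconnected, manifold of the same dimension.

### Equilibrium states

Let $\mu$ be an ergodic hyperbolic equilibrium state of a Hölder potential. By [S1, BO1], $\mu=\pi_*\hat\mu$, where $\pi$ is a Hölder semiconjugacy from a transitive countable Markov shift, and $\hat\mu$ is an equilibrium state of the lifted potential.

By Buzzi and Sarig [BzS], the restriction of $\hat\mu$ to a suitable cylinder is equivalent to the product of its future and past marginals. See [S2, §3.1], [S2, §4] for the reduction to a mixing shift, and also [BO2].

Let $U$ and $S$ be these spaces of futures and pasts, with the normalized marginals. Let $\Phi(u,s)$ be the image under $\pi$ of the concatenated sequence. Fix $u_0,s_0$, and put $Y_j=f^j\Phi(u,s_0)$ and $Y_{-j}=f^{-j}\Phi(u_0,s)$. Hölder continuity of $\pi$ gives the approximation property.

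### The intermittent maps of [AFF]

For every parameter in $(0,1)$, the first-return map to $[1/2,1]$ has full branches and bounded distortion. In the natural extension over $[1/2,1]$, let $u=X_0$ and let $s$ be the sequence of past branches. By bounded distortion, their joint law is equivalent to the product of its marginals.

Put $Y_j=X_j$, and let $Y_{-j}$ be the backward orbit of $3/4$ along $s$. Neither inverse branch of the original map expands. One contracts by $1/2$ and is used with positive frequency. This gives a Hopf product.

The distribution function of $\mu$ is Hölder. Hence Theorem D applies to all targets made of boundedly many intervals.

## 3. Independence

**Lemma 1** (Eagleson). *If $\mathbb P(E_n\triangle T^{-1}E_n)\to0$ and $Q\ll\mathbb P$, then $Q(E_n)-\mathbb P(E_n)\to0$.*

*Proof.* Let $h=dQ/d\mathbb P$. For fixed $k$,
$$\int_{E_n}h\circ T^k\,d\mathbb P=Q(T^kE_n)=Q(E_n)+o(1).$$
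Average over $0\le k<K$. The averages of $h\circ T^k$ converge to $1$ in $L^1$ as $K\to\infty$. ∎

**Proposition 2.** *Suppose the process has a Hopf product. Let $I_1,\dots,I_k$ be disjoint bounded intervals, and let $(A_n^1),\dots,(A_n^k)$ be regular. Put $Z_n^i=\#\{j\in nI_i\cap\mathbb Z:X_j\in A_n^i\}$. For all integers $a_1,\dots,a_k$,*
$$\mathbb P(Z_n^i=a_i\text{ for all }i)-\prod_i\mathbb P(Z_n^i=a_i)\to0.$$

*Proof.* Order the intervals from left to right. By induction it suffices to prove asymptotic independence of
$$E_n^-=\{Z_n^i=a_i\text{ for }i<k\},\qquad E_n^+=\{Z_n^k=a_k\}.$$
By stationarity we may shift time so that $E_n^-$ involves only times in $[-Ln,0]$ and $E_n^+$ only times in $[1,Ln]$, for a constant $L$.

Composing with $T$ changes $Z_n^i$ with probability at most $2\mu(A_n^i)\to0$. So Lemma 1 applies to $E_n^-$, $E_n^+$ and their intersection. It is therefore enough to prove asymptotic independence under $Q$.

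Fix $\varepsilon>0$. Define $\tilde E_n^\pm\subset U\times S$ like $E_n^\pm$, but ignore the times $|j|\le\varepsilon n$ and replace $X_j$ by $Y_j$. The event $\tilde E_n^+$ depends only on $u$, and $\tilde E_n^-$ only on $s$. They are exactly independent.

The events $\Phi^{-1}E_n^\pm$ and $\tilde E_n^\pm$ can differ only if one of the following happens.

1. $X_j\in A_n^i$ for some $i$ and some $|j|\le\varepsilon n$.
2. $X_j\in\partial_{e^{-\lambda\varepsilon n}}A_n^i$ for some $i$ and some $|j|\le Ln$.
3. $d(X_j\circ\Phi,Y_j)>e^{-\lambda|j|}$ for some $|j|>\varepsilon n$.

The first event has $\mathbb P$-probability at most $C\varepsilon+o(1)$. The second has $\mathbb P$-probability $o(1)$, by regularity. The third has $m$-probability $o(1)$. Since $Q\ll\mathbb P$,
$$\lim_{\varepsilon\to0}\limsup_n\ m(\Phi^{-1}E_n^\pm\triangle\tilde E_n^\pm)=0.$$
The proposition follows. ∎

**Proof of Theorem D.** We have $\mathbb EN_n(I)\to\tau|I|$ for bounded intervals $I$, so $(N_n)$ is tight. Let $N$ be a subsequential limit. By Fatou's lemma its intensity is at most $\tau$ times Lebesgue measure. It has no fixed atoms, so counts in intervals converge jointly.

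The process $N$ is stationary, and it has independent increments by Proposition 2. Hence $t\mapsto N(0,t]$ is an integer-valued subordinator, that is, a compound Poisson process. This gives the stated limit of $\mathbb P(N_n(0,t]=0)$.

Put $\kappa'=1-\theta\,\mathbb ED$ and $p_n(K)=\mathbb P(N_n[-1,1]>K\mid X_0\in A_n)$. For an integer $L\ge1$, let $Z_n=N_n(0,L]$. We have $\mathbb EZ_n\to\tau L$ and $\mathbb EN(0,L]=\tau L(1-\kappa')$. Truncated expectations converge, so
$$\tau L\kappa'=\lim_K\lim_n\mathbb E[Z_n;Z_n>K]=\lim_K\lim_n\sum_{j=1}^{Ln}\mathbb P(X_j\in A_n,\ Z_n>K).$$
For $L=1$, each summand is at most $\mu(A_n)p_n(K)$. For $L>2$, each summand with $n<j\le(L-1)n$ is at least $\mu(A_n)p_n(K)$. Therefore $\kappa'\le\kappa\le\kappa'L/(L-2)$. Let $L\to\infty$. ∎

## 4. Typical points have no clusters

We use a dimension condition and an annulus condition.

**(Dim)** There is $\delta>0$ such that, for $\mu$-almost every $x$, $\mu(B(x,r))\le r^\delta$ for all small $r$.

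**(Ann)** at $x$: for every $a>0$, $\ \mu\{y:|d(x,y)-r|\le e^{-r^{-a}}\}=o(\mu(B(x,r)))$ as $r\to0$.

**Theorem 3.** *Suppose the process has a Hopf product and satisfies (Dim), and that $X_j\ne X_0$ almost surely for each $j\ge1$. Then almost every point satisfying (Ann) is a Poisson point.*

We first prove two lemmas under these hypotheses.

**Lemma 4.** *There are a constant $C_1$ and events $\Gamma_i$ increasing to a set of full measure such that, for all $j\ge i$, $z\in M$ and $r>0$,*
$$\mathbb P\big(\Gamma_i\cap\{X_0,X_j\in B(z,r)\}\big)\le C_1\,\mu\big(B(z,r+2e^{-\lambda j/3})\big)^2.$$

*Proof.* Let $h=dQ/d\mathbb P$. Choose $C_0$ and $k_0$ so that
$$Z=\{h\circ\Phi\le C_0,\ \ d(X_j\circ\Phi,Y_j)\le e^{-\lambda|j|}\text{ for all }|j|\ge k_0\}$$
has $m(Z)>0.9$. Let $U'$ be the set of $u$ whose section $\{s:(u,s)\in Z\}$ has measure at least $1/2$. Define $S'$ symmetrically. Both have measure above $0.8$, so $Z'=Z\cap(U'\times S')$ has measure above $1/2$.

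Let $Q'=\Phi_*(m|_{Z'})$. The event $R=\{dQ'/d\mathbb P\ge1/2\}$ has positive probability.

Write $B^w=B(z,r+w)$ and $B=B^0$. Let $k,l\ge k_0$ and $w\ge\max(e^{-\lambda k},e^{-\lambda l})$. By the definition of $U'$,
$$\tfrac12\,m_U(U'\cap\{Y_l\in B^w\})\le Q(h\le C_0,\ X_l\in B^{2w})\le C_0\,\mu(B^{2w}).$$
The same bound holds for $S'$ and $Y_{-k}$. Consequently
$$\begin{aligned}\mathbb P(R\cap\{X_{-k},X_l\in B\})&\le2Q'(X_{-k},X_l\in B)\\&\le2\,m_S(S'\cap\{Y_{-k}\in B^w\})\;m_U(U'\cap\{Y_l\in B^w\})\\&\le8C_0^2\,\mu(B^{2w})^2.\end{aligned}\tag{1}$$

Put $\Gamma_i=\emptyset$ for $i<3k_0$. For $i\ge3k_0$, let $\Gamma_i$ be the set of $\omega$ such that
$$\#\{k\in(j/3,2j/3]:T^k\omega\in R\}\ge j\,\mathbb P(R)/4\qquad\text{for all }j\ge i.$$
These sets exhaust $\Omega$ modulo a null set, by the ergodic theorem. For $j\ge i$, stationarity gives
$$\mathbb P(\Gamma_i\cap\{X_0,X_j\in B\})\le\frac4{j\,\mathbb P(R)}\sum_{j/3<k\le2j/3}\mathbb P(R\cap\{X_{-k},X_{j-k}\in B\}).$$
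Apply (1) with $w=e^{-\lambda j/3}$. ∎

**Lemma 5.** *Almost surely, $\inf_{j\ge1}j^{2/\delta}d(X_0,X_j)>0$.*

*Proof.* Let $M_i=\{y:\mu(B(y,r))\le r^\delta\text{ for all }r\le1/i\}$. Put $\rho=j^{-2/\delta}$, and take a maximal $\rho$-separated set $\{z_k\}$ in $M_i$. If $X_0\in M_i$ and $d(X_0,X_j)\le\rho$, then both points lie in some $B(z_k,2\rho)$. For large $j$, Lemma 4 and bounded overlap give
$$\mathbb P\big(\Gamma_i\cap\{X_0\in M_i,\ d(X_0,X_j)\le\rho\}\big)\le C_1\sum_k\mu(B(z_k,3\rho))^2\le C\rho^\delta=Cj^{-2}.$$
Apply the Borel–Cantelli lemma and let $i\to\infty$. Almost surely $d(X_0,X_j)>j^{-2/\delta}$ for all large $j$. The finitely many remaining distances are positive by hypothesis. ∎

**Proof of Theorem 3.**

*Step 1: a bound for every return time.* The events
$$G_i=\Gamma_i\cap\{d(X_0,X_j)\ge j^{-2/\delta}/i\text{ for all }j\ge1\}$$
increase to a set of full measure. Apply the differentiation theorem to the functions $\mathbb P(G_i^c\mid X_0=x)$, which decrease to zero almost everywhere. For almost every $x$ we obtain
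$$\lim_{i\to\infty}\lim_{r\to0}\mathbb P(G_i^c\mid X_0\in B(x,r))=0.\tag{2}$$
Fix $x\in\operatorname{supp}\mu$ satisfying (2), (Ann) and the bound in (Dim).

Fix $i$ and take $r$ small. If $G_i$ meets $\{X_0,X_j\in B(x,r)\}$ with $j\geq 1$, then $j\ge(2ir)^{-\delta/2}$. Hence $j\ge i$ and $2e^{-\lambda j/3}\le e^{-r^{-\delta/4}}$. Lemma 4 and (Ann) give, for all small $r$,
$$\mathbb P(G_i\cap\{X_0,X_j\in B(x,r)\})\le2C_1\mu(B(x,r))^2\qquad\text{for every }j\ge1.\tag{3}$$

*Step 2: the targets are regular.* For $b>0$, let $r_n=\inf\{r:\mu(B(x,r))\ge b/n\}$. Then $r_n>0$ and $r_n\to0$. The set $\{n\psi_x<b\}$ is the open ball of radius $r_n$. Its measure is at most $b/n$, while the closed ball $B_n=B(x,r_n)$ has measure at least $b/n$. By (Ann), both measures are asymptotic to $b/n$.

Also $b/n\le r_n^\delta$. So for each $\varepsilon>0$ we have $r_n^{-\delta/2}\le\varepsilon n$ for large $n$. By (Ann) again, these balls form a regular sequence.

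Let $J\subset[0,b)$ be a finite union of intervals of the form $[a,a')$. It follows that $A_n=\{n\psi_x\in J\}\subset B_n$ is regular and that $n\mu(A_n)\to|J|$.

*Step 3: void probabilities.* Let $I'$ be an interval of length $t$, and let $p_n$ be the probability of a visit to $A_n$ during $nI'$. A union bound gives $\limsup p_n\le t|J|$. Decomposing according to the last visit and using (3),
$$p_n\ge(nt+O(1))\Big[\mu(A_n)-\mathbb P(G_i^c\cap\{X_0\in B_n\})-2C_1nt\,\mu(B_n)^2\Big].$$
Let $n\to\infty$ and then $i\to\infty$. By (2),
$$\liminf_n p_n\ge t|J|-2C_1b^2t^2.$$

Now cut a bounded interval $I$ into $k$ equal parts. By Proposition 2, every limit point of $\mathbb P(\mathcal N_n(I\times J)=0)$ has the form $(1-|I||J|/k+O(k^{-2}))^k$. Letting $k\to\infty$ shows that the limit is $e^{-|I||J|}$.

A finite union $W$ of bounded half-open rectangles is a union of sets $I_l\times J_l$ of this kind with disjoint $I_l$. Proposition 2 gives $\mathbb P(\mathcal N_n(W)=0)\to e^{-|W|}$. Step 2 gives $\mathbb E\mathcal N_n(W)\to|W|$. By Kallenberg's criterion [K, Prop. 16.17], these two limits imply convergence to the Poisson process. ∎

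**Proof of Theorem B.** By the differentiation theorem, for $\mu$-almost every $x$ we have $\mu(B(x,r))\sim c(x)r^{\dim M}$ with $0<c(x)<\infty$. This gives (Dim) and (Ann). A non-atomic ergodic measure gives zero mass to periodic points. Apply Theorem 3, and §2 for hard balls. ∎

## 5. Thin annuli

This section proves Theorem C and is independent of §§2–4. We may assume $\alpha\le1$.

By [LS] and [LY, §3 and Cor. 5.3], with [Br] for $C^{1+\alpha}$ regularity, there is a measurable partition $\xi$ subordinate to unstable manifolds with the following properties.

- The partitions $\xi_n=f^{-n}\xi$ become finer as $n$ increases, and $H(\xi_1\mid\xi)=h_\mu(f)\in(0,\infty)$.
- For almost every $z$ and every $z'\in\xi(z)$, the distance $d(f^{-n}z,f^{-n}z')$ tends to zero exponentially.
- There are $C,\gamma>0$ and a set of $z$ of positive measure on which $\operatorname{diam}f^{-n}(\xi(z))\le Ce^{-3\gamma n}$ for all $n\ge0$.

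For large $n$, a typical orbit visits the last set at some time in $[n/2,n]$. Hence, for almost every $y$,
$$\operatorname{diam}\xi_n(y)\le e^{-\gamma n}\qquad\text{for all large }n.\tag{4}$$

Write $\mu_z$ for the conditional measures on $\xi$. The conditional measures on $\xi_n$ are $\mu_y^n=f^{-n}_*\mu_{f^ny}$. For $z'\in\xi(z)$ and large $n$, put
$$w_n=w_n(z,z')=\exp_{f^{-n}z}^{-1}(f^{-n}z').$$

### 5.1. Directions in which the measure is spread out

**Lemma 6.** *There exist a Lyapunov exponent $\chi>0$, a non-zero measurable invariant subbundle $V$ of its Oseledets bundle, a set $\Gamma$ of positive measure, and constants $\eta\in(0,\chi/10]$, $p\in(0,1)$ and $n_0$, with the following property.*

*Let $z\in\Gamma$, and let $\ell$ be a linear form on $V(z)$. For every $z'$ in a set of $\mu_z$-measure at least $p$, there is $\zeta\in V(z)$ such that*
$$|\ell(\zeta)|\ge p\|\ell\|,\qquad |w_n-Df^{-n}\zeta|+|w_n|^2\le e^{-(\chi+5\eta)n}\quad\text{for all }n\ge n_0.\tag{5}$$

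*Proof.* Let $\chi_i$ and $E_i$ be the exponents and Oseledets spaces. For almost every $z$, the map $Df^n:E_i(f^{-n}z)\to E_i(z)$ multiplies all lengths by $e^{\chi_in+o(n)}$, and the projections onto $E_i(f^{-n}z)$ have norm $e^{o(n)}$.

*Linearization.* This step is a classical argument of Perron type. For $z'\in\xi(z)\setminus\{z\}$, put
$$\varrho=-\limsup_n\tfrac1n\log|w_n|,\qquad\varrho'=(1+\alpha)\varrho.$$
We have $\varrho>0$, and $\varrho<\infty$ because $f$ is Lipschitz. Taylor's formula gives
$$|w_n-Df^{-1}w_{n-1}|\le C|w_{n-1}|^{1+\alpha}\le e^{-\varrho'n+o(n)}.$$
Let $u_n^i$ be the $E_i(z)$-component of $Df^nw_n$. Then $|u_n^i-u_{n-1}^i|\le e^{(\chi_i-\varrho')n+o(n)}$.

If $\chi_i<\varrho'$, the sequence $u_n^i$ converges; call its limit $u^i$. Otherwise put $u^i=0$. In both cases $|u_n^i-u^i|\le e^{(\chi_i-\varrho')n+o(n)}$. Applying $Df^{-n}$, we obtain
$$\Big|w_n-\sum_iDf^{-n}u^i\Big|\le e^{-\varrho'n+o(n)}.\tag{6}$$
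Since $\varrho'>\varrho$, some $u^i$ is non-zero, and $\varrho$ is the least $\chi_i$ with $u^i\ne0$.

Give pairs $(z,z')$ the measure $d\mu_z(z')\,d\mu(z)$. Pairs with $z'\ne z$ have positive measure, because $H(\xi_1\mid\xi)>0$. Let $\chi$ be the least value that $\varrho$ takes with positive probability. Let $\zeta(z,z')$ be the vector $u^i$ for $\chi_i=\chi$, and put $\zeta(z,z)=0$.

As a limit of components of $Df^nw_n$, the map $\zeta$ is measurable and satisfies $\zeta(fz,fz')=Df\,\zeta(z,z')$. It is non-zero with positive probability.

Choose $\eta>0$ so that $10\eta$ is at most $\alpha\chi$ and at most every gap between distinct exponents. By (6), almost every pair satisfies
$$|w_n-Df^{-n}\zeta(z,z')|+|w_n|^2\le e^{-(\chi+10\eta)n+o(n)}.\tag{7}$$

*The bundle.* Let $V(z)$ be the smallest linear subspace containing $\zeta(z,z')$ for $\mu_z$-almost every $z'$. It is measurable, being the range of $\int\zeta\otimes\zeta\,(1+|\zeta|^2)^{-1}d\mu_z$.

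Since $H(\xi_1\mid\xi)<\infty$, we have $f^{-1}_*\mu_{fz}=\mu_z(\cdot\mid\xi_1(z))\ll\mu_z$. Equivariance of $\zeta$ then gives $V(fz)\subset Df\,V(z)$. So $\dim V$ is non-increasing along orbits, and is constant by ergodicity. Hence $V$ is invariant and non-zero.

*Uniform constants.* The function $\ell\mapsto\int\min(1,|\ell(\zeta)|)\,d\mu_z$ is continuous and positive on the unit sphere of $V(z)^*$. Choose $p>0$ so that its minimum is at least $3p$ on a set of $z$ of positive measure. There $\mu_z(|\ell(\zeta)|\ge p\|\ell\|)\ge2p$ for every $\ell$.

By (7), for some $n_0$ this set has a subset $\Gamma$ of positive measure on which the second condition in (5) fails with $\mu_z$-probability at most $p$. ∎

### 5.2. Transverse level sets carry little mass

For an integer $n_1$, let $G=G(n_1)$ be the set of typical points $y$ such that, for every $n\ge n_1$:

- $\operatorname{diam}\xi_n(y)\le e^{-\gamma n}$;
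- $\|Df^n|_{V(y)}\|\le e^{(\chi+\eta)n}$;
- $f^ky\in\Gamma$ for some $k\in[n,2n]$.

These sets increase to a set of full measure, by (4) and the theorems of Oseledets and Birkhoff.

**Lemma 7.** *There are $C,\beta>0$, independent of $n_1$, with the following property. Let $F$ be a $C^2$ function on $M$ whose gradient and Hessian have norm at most $1$. Let $N$ be sufficiently large in terms of $n_1$, let $L\ge N$, and let $r\ge e^{-N}$. For every $x\in M$, the set*
$$Z=\{y\in G\cap B(x,r):\ |F(y)|\le e^{-L},\ \ \|dF_y|_{V(y)}\|\ge e^{-N}\}$$
*satisfies $\mu(Z)\le C(N/L)^\beta\,\mu(B(x,2r))$.*

*Proof.* Let $y\in Z$ and $n\ge N/\eta$, and suppose $z=f^ny\in\Gamma$. The form $\ell=dF_y\circ Df^{-n}|_{V(z)}$ satisfies
$$\|\ell\|\ge e^{-N-(\chi+\eta)n}\ge e^{-(\chi+2\eta)n}.$$
Let $z'$ be one of the points given by Lemma 6, and put $y'=f^{-n}z'=\exp_yw_n$. Taylor's formula and (5) give
$$|F(y')-F(y)|\ge pe^{-(\chi+2\eta)n}-e^{-(\chi+5\eta)n}\ge e^{-2\chi n},$$
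provided $N$ is large. Thus
$$\mu_y^n\{|F-F(y)|\ge e^{-2\chi n}\}\ge p.\tag{8}$$

We apply this at a sequence of well separated scales. Fix an integer $q\ge2$ with $q\gamma\ge5\chi$, and put
$$m_k=q^k\lceil N/\min(\eta,\gamma)\rceil,\qquad t_k=e^{-5\chi m_k}.$$
Let $K$ be the least $k\ge0$ with $5\chi m_k>L$. For $0\le k<K$, let $H_k$ be the set of $y$ satisfying both of the following conditions:

(a) $\mu_y^n(|F|>2t_k)\ge p$ for some $n\in[m_k,2m_k]$;

(b) $\mu_y^{m_{k+1}}(|F|\le2t_k)=1$.

We claim that $Z\subset H_k$. Let $y\in Z$, so that $|F(y)|\le t_k$. Choose $n\in[m_k,2m_k]$ with $f^ny\in\Gamma$. Since $e^{-2\chi n}\ge e^{-4\chi m_k}>3t_k$, inequality (8) gives (a). Since $\operatorname{diam}\xi_{m_{k+1}}(y)\le e^{-\gamma qm_k}\le t_k$, condition (b) holds too.

The set $H_k$ is $\xi_{m_{k+1}}$-measurable. By (b), it is contained in $\{|F|\le2t_k\}$ modulo a null set. Let $J_n$ be the set where $n$ is the first index witnessing (a). The sets $J_n$ are disjoint, and $J_n$ is $\xi_n$-measurable. Conditioning first on $\xi_n$, we get
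$$\mu(H_k\mid\xi_{m_k})\le\sum_n\mu\big(J_n\cap\{|F|\le2t_k\}\mid\xi_{m_k}\big)\le(1-p)\sum_n\mu(J_n\mid\xi_{m_k})\le1-p.$$

Finally let $H_{-1}=\{y:\mu_y^{m_0}(B(x,2r))=1\}$. It is $\xi_{m_0}$-measurable and has measure at most $\mu(B(x,2r))$. It contains $Z$, because $e^{-\gamma m_0}\le r$. Successive conditioning gives
$$\mu(Z)\le\mu(H_{-1}\cap H_0\cap\dots\cap H_{K-1})\le(1-p)^K\mu(B(x,2r)).$$
The definition of $K$ gives $q^K\ge cL/N$ for a constant $c>0$. The lemma follows with $\beta=-\log(1-p)/\log q$. ∎

### 5.3. Proof of Theorem C

We apply Lemma 7 twice: first in the centre of the sphere, and then in the point on it.

Choose a measurable unit vector $v(y)\in V(y)$. By Lusin's theorem, it suffices to prove the theorem almost everywhere on a compact set $G'\subset G(n_1)$ on which $v$ is continuous. Put $b=5/\beta$ and $A=1+2b$. These do not depend on $G'$.

Choose a smooth function $\Delta$ on $M\times M$ that equals $c\,d(x,y)^2$ near the diagonal. By scaling, take $c\in(0,1]$ so small that its covariant derivatives of orders one to three have norm at most $1$. For $y\in G'$, put
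$$F_y(x)=\partial_y\Delta(x,y)\,v(y).$$
Near the diagonal, $F_y(x)=-2c\langle\exp_y^{-1}x,v(y)\rangle$. By uniform continuity of $v$,
$$|(dF_y)_x\,v(x)|\ge c\qquad\text{for all sufficiently close }x,y\in G'.\tag{9}$$

*Step 1: tangencies are rare.* Let $k$ be large and $r=e^{-k}$. Define
$$\mathcal T_k=\{(x,y)\in G'\times G':\ d(x,y)\le r,\ \ |F_y(x)|\le e^{-k^{1+b}}\}.$$
Apply Lemma 7 to $F_y$ with $N=k$ and $L=k^{1+b}$. By (9), for every $y\in G'$,
$$\mu\{x:(x,y)\in\mathcal T_k\}\le Ck^{-5}\mu(B(y,2r)).$$
Write $\mathcal T_k(x)=\{y:(x,y)\in\mathcal T_k\}$. For pairs in $\mathcal T_k$ we have $B(y,2r)\subset B(x,3r)$. So Fubini's theorem gives
$$\int\frac{\mu(\mathcal T_k(x))}{\mu(B(x,3r))}\,d\mu(x)\le Ck^{-5}.$$
By Markov's inequality and the Borel–Cantelli lemma, for almost every $x$ and all large $k$,
$$\mu(\mathcal T_k(x))\le k^{-3}\mu(B(x,3r)).\tag{10}$$

*Step 2: weak doubling.* This estimate is standard; compare [PUZ]. Partition $M$ into the nearest-point cells of a maximal $r/12$-separated set $\{z_l\}$. Each cell has diameter at most $r/6$. Integrating cell by cell and using bounded overlap,
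$$\int\frac{\mu(B(x,3r))}{\mu(B(x,r/6))}\,d\mu(x)\le\sum_l\mu(B(z_l,4r))\le C.$$
Hence, for almost every $x$ and all large $k$,
$$\mu(B(x,3r))\le k^2\mu(B(x,r/6)).\tag{11}$$

*Step 3: all radii at once.* Let $x\in G'$ be a $\mu$-density point of $G'$ satisfying (10) and (11). Every small $s$ lies in $[r/6,r/2]$ for some $r=e^{-k}$. Put
$$w=e^{-|\log s|^A}\le e^{-k^A},\qquad\mathcal A=\{y:|d(x,y)-s|\le w\}\subset B(x,r).$$
The function $F=\Delta(x,\cdot)-cs^2$ satisfies $|F|\le e^{-k^A}$ on $\mathcal A$. Its derivative at $y$ in the direction $v(y)$ is $F_y(x)$. This exceeds $e^{-k^{1+b}}$ in absolute value for $y\in(\mathcal A\cap G')\setminus\mathcal T_k(x)$.

Apply Lemma 7 with $N=k^{1+b}$ and $L=k^{1+2b}$. Together with (10) and (11), it gives
$$\mu(\mathcal A\cap G')\le(k^{-3}+Ck^{-5})\,\mu(B(x,3r))\le2k^{-1}\mu(B(x,s)).$$
Since $x$ is a density point,
$$\mu(\mathcal A\setminus G')=o\big(\mu(B(x,s+w))\big)=o\big(\mu(B(x,s))+\mu(\mathcal A)\big).$$
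Adding the two estimates gives $\mu(\mathcal A)=o(\mu(B(x,s)))$. ∎

## 6. Proof of Theorem A

By §2, $\mu$ has a Hopf product. It is ergodic of positive entropy, so periodic points have measure zero. Theorem C gives (Ann) almost everywhere, since $|\log r|^A\le r^{-a}$ for small $r$.

It remains to check (Dim). Let $h=h_\mu(f)$, and let $L\ge2$ be a Lipschitz constant for $f$. By the Brin–Katok theorem [BK], for almost every $x$ there is $\varepsilon>0$ such that, for large $k$,
$$\mu\{y:d(f^jx,f^jy)\le\varepsilon\text{ for }0\le j<k\}\le e^{-kh/2}.$$
This set contains $B(x,\varepsilon L^{-k})$. So (Dim) holds with $\delta=h/(3\log L)$, and Theorem 3 applies. ∎

**On the hypotheses.** "Almost every" cannot be replaced by "every", because of clustering at periodic points.

Hyperbolicity cannot be dropped either; compare [GRS]. Take the product of a hyperbolic automorphism of $\mathbb T^2$ with a circle rotation whose irrational angle is within $q^{-20}$ of a fraction of denominator $q$, for infinitely many $q$. Volume is ergodic and has maximal, positive entropy. A ball of radius $q^{-2}$ has measure of order $q^{-6}$. For $O(q^6)$ steps, the circle coordinate stays within $q^{-2}$ of an orbit of period $q$. So the ball is visited in that time with probability $O(1/q)$, and no point is a Poisson point.

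## References

[AFF] M. Abadi, A. C. M. Freitas, J. M. Freitas, *Dynamical counterexamples regarding the Extremal Index and the mean of the limiting cluster size distribution*, arXiv:1808.02970.

[BK] M. Brin, A. Katok, *On local entropy*, Lecture Notes in Math. 1007 (1983).

[BO1] S. Ben Ovadia, *Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds*, J. Mod. Dyn. 13 (2018).

[BO2] S. Ben Ovadia, *Invariant family of leaf measures and the Ledrappier–Young property for hyperbolic equilibrium states*, Ergodic Theory Dynam. Systems 43 (2023).

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[Br] A. Brown, *Smoothness of stable holonomies inside center-stable manifolds*, Ergodic Theory Dynam. Systems 42 (2022).

[BS1] L. Bunimovich, Y. Su, *Poisson approximations and convergence rates for hyperbolic dynamical systems*, arXiv:2103.05418.

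[BS2] L. Bunimovich, Y. Su, *Back to boundaries in billiards*, arXiv:2203.00785.

[BSTV] H. Bruin, B. Saussol, S. Troubetzkoy, S. Vaienti, *Return time statistics via inducing*, Ergodic Theory Dynam. Systems 23 (2003).

[BT] H. Bruin, M. Todd, *Return time statistics of invariant measures for interval maps with positive Lyapunov exponent*, Stoch. Dyn. 9 (2009).

[BuSe] Z. Buczolich, S. Seuret, *Measures, annuli and dimensions*, arXiv:2111.09379.

[BzS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).

[CC] J.-R. Chazottes, P. Collet, *Poisson approximation for the number of visits to balls in non-uniformly hyperbolic dynamical systems*, Ergodic Theory Dynam. Systems 33 (2013).

[DFL] D. Dolgopyat, B. Fayad, S. Liu, *Multiple Borel–Cantelli lemma in dynamics and MultiLog law for recurrence*, arXiv:2103.08382.

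[E] G. K. Eagleson, *Some simple conditions for limit theorems to be mixing*, Theory Probab. Appl. 21 (1976).

[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FFT] A. C. M. Freitas, J. M. Freitas, M. Todd, *Hitting time statistics and extreme value theory*, Probab. Theory Related Fields 147 (2010).

[GRS] S. Galatolo, J. Rousseau, B. Saussol, *Skew products, quantitative recurrence, shrinking targets and decay of correlations*, Ergodic Theory Dynam. Systems 35 (2015).

[HHL] T. Hsing, J. Hüsler, M. R. Leadbetter, *On the exceedance point process for a stationary sequence*, Probab. Theory Related Fields 78 (1988).

[HW] N. Haydn, K. Wasilewska, *Limiting distribution and error terms for the number of visits to balls in non-uniformly hyperbolic dynamical systems*, arXiv:1402.2990.

[K] O. Kallenberg, *Foundations of Modern Probability*, 2nd ed., Springer, 2002.

[KS] A. Katok, J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222 (1986).

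[KSS] A. Krámli, N. Simányi, D. Szász, *A "transversal" fundamental theorem for semi-dispersing billiards*, Comm. Math. Phys. 129 (1990).

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. 122 (1985).

[PS] F. Pène, B. Saussol, *Poisson law for some nonuniformly hyperbolic dynamical systems with polynomial rate of mixing*, arXiv:1401.3599.

[PUZ] Ł. Pawelec, M. Urbański, A. Zdunik, *Thin annuli property and exponential distribution of return times for Weakly Markov systems*, arXiv:1605.06917.

[S1] O. Sarig, *Symbolic dynamics for surface diffeomorphisms with positive entropy*, J. Amer. Math. Soc. 26 (2013).

[S2] O. Sarig, *Bernoulli equilibrium states for surface diffeomorphisms*, arXiv:1107.3711.

[Si1] N. Simányi, *The complete hyperbolicity of cylindric billiards*, Ergodic Theory Dynam. Systems 22 (2002).

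[Si2] N. Simányi, *Singularities and non-hyperbolic manifolds do not coincide*, Nonlinearity 26 (2013).

[Z] R. Zweimüller, *Hitting times and positions in rare events*, arXiv:1810.10381.
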